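\documentclass{article}
\usepackage{amssymb,amsmath,theorem}

\def\sm{\smallskip}
\newcounter{punct}
\def\punct{\refstepcounter{punct}{\arabic{punct}. }}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Z{{\mathbb Z}} \def\T{{\mathbb T}}
\def\Ams{\mathrm{Ams}} \def\Diff{\mathrm{Diff}} \def\PSL{\mathrm{PSL}}
\def\SL{\mathrm{SL}} \def\SO{\mathrm{SO}}
\def\vol{\mathop{\mathrm{vol}}\nolimits}
\def\Int{\mathop{\mathrm{int}}\nolimits}
\def\dist{\mathop{\mathrm{dist}}\nolimits}
\def\frg{\mathfrak g} \def\cA{\mathcal A} \def\cB{\mathcal B}
\def\wt{\widetilde} \def\wh{\widehat} \def\ov{\overline} \def\pa{\partial}
\def\le{\leqslant} \def\ge{\geqslant} \def\phi{\varphi} \def\epsilon{\varepsilon}

\begin{document}

\begin{center}
\bf\large
In dimension $\ge 4$, the group of volume preserving diffeomorphisms
has property (T) exactly when the fundamental group does
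\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small Let $M$ be a closed connected manifold of dimension $\ge4$ with a volume form.
We prove that the identity component of the group of smooth volume preserving
diffeomorphisms of $M$ has Kazhdan's property (T) if and only if $\pi_1(M)$ has it.
In this case there is a finite Kazhdan set. For $M=S^n$ we also prove that the stabilizer
of a hemisphere is a spherical subgroup, and we list all spherical functions.}

\sm

{\bf \punct Property (T) and sphericity.}
All unitary representations below are strongly continuous.
A topological group $G$ has {\it property} (T) if there are a compact set $F\subset G$
(a {\it Kazhdan set}) and a constant $C$ such that
$$
\dist(\xi,H^G)\le C\sup_{s\in F}\|\rho(s)\xi-\xi\|
$$
for every unitary representation $(\rho,H)$ and every $\xi\in H$. Here $H^G$ is the space
of fixed vectors; see \cite{BHV}. A subgroup $K\subset G$ is {\it spherical} if $\dim H^K\le1$
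in all irreducible representations. The matrix elements $\langle\rho(g)\eta,\eta\rangle$
of unit vectors $\eta\in H^K$ in such representations are the {\it spherical functions}.

\sm

Neretin \cite{N1} proved that $\PSL_2(\R)$ is spherical in the group of $C^3$-diffeomorphisms
of the circle. The spherical functions of this pair have not been classified. Among them are functions
$\exp(-t\|b(g)\|^2)$, where $b$ is an unbounded cocycle, see \cite{N2}, \S IX.6, and \cite{Nav}.
They tend to $1$ as $t\to0$, and $\Diff(S^1)$ does not have property (T).
Groups of diffeomorphisms in higher dimensions also have many unitary representations,
see \cite{VGG}, \cite{Ism}, and no classification is known.
We ask whether the trivial representation is isolated among them, in the volume preserving case.

Property (T) is known for loop groups of $\SL_m(\C)$, $m\ge3$ \cite{Sha}, for the unitary group
of a Hilbert space \cite{Bek}, and for all Roelcke precompact Polish groups \cite{Iba}.
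The last class contains the group $\Ams$ of measure preserving transformations of a segment,
whose representations were classified in \cite{N3}. These results do not apply to smooth
diffeomorphisms: the $C^\infty$-topology is much finer than convergence in measure, and the
length $\log\|Dg\|_\infty$ is unbounded. For recent work on related questions, see
\cite{SS} (Brin--Thompson groups) and \cite{LM} (measure preserving actions of Kazhdan groups).
We have not found a published result on property (T) for the groups considered below in dimension $\ge3$.

\sm

{\bf \punct Statements.} Let $M$ be a closed connected manifold of dimension $n$ with a volume form
$\mu$, and let $\pi=\pi_1(M)$. Denote by $G$ the identity component of the group of
$C^\infty$-diffeomorphisms preserving $\mu$, with the $C^\infty$-topology.

\begin{theorem}\label{th:T}
Let $n\ge4$, and let $\pi$ have property {\rm(T)}. Then $G$ has property {\rm(T)} and admits
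a finite Kazhdan set.
\end{theorem}

\begin{theorem}\label{th:converse}
Let $n\ge2$. If $G$ has property {\rm(T)}, then so does $\pi$.
\end{theorem}

{\sc Remark.} a) Theorem \ref{th:T} covers the spheres $S^n$, $n\ge4$, and all other simply connected
closed manifolds of these dimensions.

b) Under its assumptions, every continuous affine isometric action of $G$ on a Hilbert space
has a fixed point (\cite{BHV}, Theorem 2.12.4). Also, one finite set of diffeomorphisms has a spectral gap
in all the spaces $L^2(M^m)$, with a bound independent of $m$.

c) For $n=2$ Theorem \ref{th:T} fails already for the sphere. The increment of the argument
of the cross-ratio of four points along an isotopy is an unbounded cocycle with values in
$L^2((S^2)^4)$, cf.\ \cite{GG}. We do not know whether Theorem \ref{th:T} holds for $n=3$.
\hfill$\boxtimes$

\sm

Next, let $M=S^n$ be the round sphere, $\mu(S^n)=1$. Let $S_+$ be a hemisphere, and let $K\subset G$
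be its stabilizer. The following counterpart of \cite{N1} comes with a complete list of spherical functions.

\begin{theorem}\label{th:spherical}
For $n\ge4$ the subgroup $K$ is spherical in $G$. The spherical functions are precisely
$$
\Phi_m(g)=\bigl(4\mu(gS_+\cap S_+)-1\bigr)^m,\qquad m=0,1,2,\dots
$$
\end{theorem}

As in \cite{N1}, the main tools are projections onto fixed vectors of noncompact subgroups.
The proof of Theorem \ref{th:T} has three parts. In Section \ref{s:balls} we control all diffeomorphisms
supported in a ball by a finite set. Hence an almost invariant vector is close to a vector fixed by
the diffeomorphisms supported in the simplices of a triangulation. In Section \ref{s:measure}
we show that near such vectors the representation is, on each ball, continuous for convergence
in measure. This allows us to exchange measurable subsets along paths. In Section \ref{s:global}
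we apply property (T) of $\pi$ to these exchanges.

\sm

{\bf \punct Preliminaries.} In Sections 3--\ref{s:global} we assume $n\ge4$.
A {\it cell} is an open subset of $M$ diffeomorphic to $\R^n$. A {\it closed ball} is a smoothly
embedded closed $n$-disk, and a {\it ball} is its interior. Embeddings of compact sets are assumed to be
defined on their neighborhoods. A {\it box} in $M$ is a volume preserving embedding of a product
of $n$ closed segments. A {\it field} is a smooth divergence free vector field.

For an open set $O\subset M$, let $G(O)\subset G$ be the group of time-one maps of smooth families of fields
$X_t$ such that $i_{X_t}\mu=d\beta_t$, where the {\it potentials} $\beta_t$ are supported in a compact subset of $O$.
If $H_1(O,\R)=0$, then every compactly supported family has such potentials. In coordinates with
$\mu=dx_1\dots dx_n$, the fields with compactly supported potentials are the sums of fields
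$$
X_{ij}(\phi)=(\pa_j\phi)\,\pa_i-(\pa_i\phi)\,\pa_j,\qquad \phi\in C_c^\infty .
$$
For a measurable $Y\subset M$, let $\Ams(Y)$ be the group of measure preserving transformations
of $M$ that are identical outside $Y$. It is a Polish group for convergence in measure.
We put $|g|=\int\dist(gx,x)\,\mu$.

We use the following standard facts. For (A) and (B), see \cite{Mos}, \cite{Kry}, \cite{Ban}, \cite{BG}.

\sm

(A) {\it Moser's theorem.} Let two volume forms on a connected manifold $W$ differ by a compactly
supported form with integral zero. Then they are related by a compactly supported diffeomorphism
isotopic to the identity. By the parametric version, if $W\subset M$ and $H_1(W,\R)=0$, then any volume preserving
diffeomorphism joined to the identity by a compactly supported isotopy of $W$ lies in $G(W)$.

Consequently, a compact set $N\subset\R^n$, with a volume form given near it, has a volume preserving
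embedding into any cell $U$ with $\vol U>\vol N$. (Identify $U$ with $\R^n$ and extend the form suitably.)

\sm

(B) If $O$ is connected, then $G(O)$ acts transitively on the volume preserving embeddings
into $O$ of a given finite disjoint union of closed balls or boxes. The group $G(O)$ is dense in $\Ams(O)$.
By (A) and the transitivity, each compact subset of a cell $U$ lies in the interior of a box in $U$.

\sm

(C) Let $(\rho,H)$ be a unitary representation of $G$; we write $g\xi$ for $\rho(g)\xi$.
For $\eta\in H$, let $\frg_\eta$ be the set of fields whose flows fix $\eta$.
This set is closed. It is a linear space by the Trotter formula, which holds in the $C^\infty$-topology
(see \cite{AS}, Chapter 8). It is invariant under its own flows, so it is a Lie algebra.
Flows of smooth families $X_t\in\frg_\eta$ fix $\eta$, by piecewise constant approximation.
Applying a partition of unity to potentials, we see that a vector fixed by groups $G(O_i)$
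is fixed by $G(\bigcup O_i)$.

\sm

(D) For a subgroup $L\subset G$, let $P_L$ be the projection onto the $L$-fixed vectors, and put
$\delta_\xi(L)=\sup_{g\in L}\|g\xi-\xi\|$. Then
$$
\|\xi-P_L\xi\|\le\delta_\xi(L)\le2\|\xi-P_L\xi\|.
$$
If $L'$ normalizes $L$, then $P_L$ and $P_{L'}$ commute, and
$\|\xi-P_LP_{L'}\xi\|\le\delta_\xi(L)+\delta_\xi(L')$.

\sm

{\bf \punct\label{s:balls} Proof of Theorem \ref{th:T}. Diffeomorphisms of a ball.}
A {\it toric chart} is a volume preserving embedding $\iota:\T^2\times V\to M$, where $\T^2$ is a product
of two circles with coordinates $\alpha$, $\theta$, and $V\subset\R^{n-2}$ is a product of closed segments.
Denote by $A(\iota)\subset G$ the Abelian group of maps
$$
(\alpha,\theta,v)\mapsto(\alpha+h_1(v),\,\theta+h_2(v),\,v),\qquad h_1,h_2\in C_c^\infty(\Int V).
$$

\begin{lemma}\label{l:mautner}
If $\eta$ is fixed by $A(\iota)$, then $\frg_\eta$ contains all fields
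$f(\theta,v)\pa_\alpha$, $f(\alpha,v)\pa_\theta$, and $X_{\alpha\theta}(\phi)$, where
$f$ and $\phi$ are supported in the interior of the chart.
\end{lemma}

{\sc Proof.} We use a form of the Mautner phenomenon, cf.\ \cite{Moo}:

{\it Let $Y\in\frg_\eta$, and let $X$ be a field with flow $g_t$. If all the fields $Y_t=(g_t)_*Y$
commute with $Y$, then $[X,Y]\in\frg_\eta$.}

Indeed, the diffeomorphism
$$
\exp\bigl(s(Y_t-Y)/t\bigr)=g_t\exp(sY/t)\,g_t^{-1}\exp(-sY/t)
$$
moves $\eta$ by at most $2\|g_t\eta-\eta\|$. As $t\to0$, it tends to $\exp(-s[X,Y])$.

Take $X=X_{v_1\theta}(\psi)$ with $\psi=\psi(\theta,v)$, and $Y=h(v)\pa_\alpha$ with $h=v_1$ near the support of $\psi$.
The fields $Y_t$ are multiples of $\pa_\alpha$ independent of $\alpha$, so they commute with $Y$. We get
$[X,Y]=(\pa_\theta\psi)\pa_\alpha\in\frg_\eta$. Any $f(\theta,v)$ is the sum of some $\pa_\theta\psi$
and a function of $v$. This gives the first family, and the second is symmetric. Finally,
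$$
[f_1(\theta,v)\pa_\alpha,\;f_2(\alpha,v)\pa_\theta]=-X_{\alpha\theta}(f_1f_2),
$$
and the products $f_1f_2$ span a dense space of functions $\phi$. \hfill$\square$

\sm

A toric chart $\iota$ in a cell $U$ is called {\it good} if there are $a,b\in G(U)$ such that
\begin{equation}\label{eq:good}
\delta_\xi(A(\iota))\le20\max\bigl(\|a\xi-\xi\|,\|b\xi-\xi\|\bigr)
\end{equation}
for all $\rho$ and $\xi$. The group $G(U)$ sends good charts to good charts.

\begin{lemma}\label{l:good}
Let $\T^2=\R^2/\Z^2$ and $\vol V<\vol U$. Then there is a good chart $\T^2\times V\to U$.
\end{lemma}

{\sc Proof.} First we extend the squares of Dehn twists of an unknotted torus to the ambient space,
cf.\ \cite{Mon}. In $\R^n=\C^2\times\R^{n-4}$ with coordinates $(z_1,z_2,y)$, identify the set $z_1z_2\ne0$
with $\T^2\times\R^{n-2}$ by
$$
2\pi\alpha=\arg z_1,\qquad 2\pi\theta=\arg z_2,\qquad v=(\log|z_1|,\log|z_2|,y).
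$$
The set $z_1\ne0$ is $S^1\times\R^{n-1}$, with coordinates $\alpha$ and $p=(\log|z_1|,z_2,y)$.
Let $R(\alpha)\in\SO(n-1)$ be the rotation of $z_2$ through the angle $4\pi\alpha$.
Since $n-1\ge3$, this loop is contractible. Let $R_\tau$ be a smooth homotopy with $R_0=1$, $R_1=R$. Put
$$
b(\alpha,p)=\bigl(\alpha,\;R_{\chi(|p|)}(\alpha)\,p\bigr),
$$
where $\chi:\R\to[0,1]$ has compact support and equals $1$ on a long segment around $0$.
Replacing $\chi$ by $t\chi$ gives a compactly supported isotopy from the identity to $b$.
Near $\T^2\times V$ we have $b(\alpha,\theta,v)=(\alpha,\theta+2\alpha,v)$. In the same way we get $a$
with $a(\alpha,\theta,v)=(\alpha+2\theta,\theta,v)$.

By (A), we can identify $\R^n$ with $U$ so that $\mu=d\alpha\,d\theta\,dv$ near $\T^2\times V$.
The complement of $\T^2\times V$ is connected. Applying (A) there, we make $a$ and $b$ volume preserving
without changing them near $\T^2\times V$. Then $a,b\in G(U)$.

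The estimate is the classical argument for $\SL_2(\Z)\ltimes\R^2$, see \cite{Bur}, \cite{Sha}.
Let $\epsilon$ be the maximum in \eqref{eq:good}. Fix $h\in C^\infty_c(\Int V)$ and consider the subgroup
$\R^2\subset A(\iota)$ of shifts by $h(v)u$, $u\in\R^2$. Let $E$ be its projection-valued measure on the dual plane,
and let $N(Z)=\|E(Z)\xi\|$. The elements $a^{\pm1}$, $b^{\pm1}$ normalize this subgroup and act on the dual
plane by $(x,y)\mapsto(x\pm2y,y)$, $(x,y\pm2x)$. Each of these maps changes $N(Z)$ by at most $\epsilon$.
The punctured plane is the disjoint union of
$$
Z=\{y\ne0,\ -1\le x/y<1\},\qquad Z'=\{x\ne0,\ -1<y/x\le1\}.
$$
Each of the two sets contains two disjoint images of the other under our four maps. So
$N_0=\max(N(Z),N(Z'))$ satisfies $\sqrt2(N_0-\epsilon)\le N_0$, and
$\|\xi-E(\{0\})\xi\|\le\sqrt2N_0\le5\epsilon$. Thus each element of our $\R^2$ moves $\xi$ by at most $10\epsilon$.
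Any element of $A(\iota)$ is a product of two such elements. \hfill$\square$

\begin{lemma}\label{l:dominate}
There is a constant $C=C(n)$ with the following property. For any cell $U$ and any box $Q$ in $U$,
there are finitely many good charts $\iota_j$ in $U$ such that, for all $\rho$ and $\xi$,
$$
\delta_\xi\bigl(G(\Int Q)\bigr)\le C\max_j\delta_\xi(A(\iota_j)).
$$
\end{lemma}

{\sc Proof.} For $2\le k\le n$, let $L_k(Q)$ be the group of time-one maps of smooth families
$\sum_{i,j\le k}X_{ij}(\phi_{ij,t})$ with $\phi_{ij,t}$ supported in a compact subset of $\Int Q$.
Then $L_n(Q)=G(\Int Q)$. We prove the statement for $L_k(Q)$ by induction on $k$.

A diagonal unimodular change of coordinates does not affect $L_k(Q)$. So we may assume
$Q=[0,c]^2\times V$, where $c<1$ is so close to $1$ that $\vol V<\vol U$.
By (B), it suffices to treat one embedding of this box. We take the restriction of
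a good chart $\iota:\T^2\times V\to U$.

For $k=2$, the vector $P_{A(\iota)}\xi$ is fixed by $L_2(Q)$, by Lemma \ref{l:mautner}.
Hence $\delta_\xi(L_2(Q))\le2\delta_\xi(A(\iota))$.

Let us pass from $k$ to $k+1$. Denote the first coordinate by $\theta$ and the others by $x_1,\dots,x_{n-1}$.
Thus $Q=[0,c]\times Q_0\subset S^1\times Q_0$. Consider two groups acting on $S^1\times Q_0$.
The group $\cA$ consists of the maps $(\theta,x)\mapsto(\theta+h(x),x)$, $h\in C_c^\infty(\Int Q_0)$.
The group $\cB$ is $L_k(Q_0)$, acting on $x$ only. Lemma \ref{l:mautner} gives
$\delta_\xi(\cA)\le2\delta_\xi(A(\iota))$.

Cover $S^1$ by the interiors of two closed arcs $J_1$, $J_2$, and let $\chi(\theta)$, $1-\chi(\theta)$ be a subordinate
partition of unity. Put $Q_i=J_i\times Q_0$, with $\theta$ as the last coordinate. Let $g_1\in\cB$ be the end of
the flow $g_t$ of a family $X_t$. The map $g'(\theta,x)=(\theta,g_{\chi(\theta)}x)$ is the time-one map of
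$\chi X_{t\chi}$, and $g_1g'^{-1}$ is the time-one map of $(1-\chi)X_{\chi+t(1-\chi)}$.
Therefore $\cB\subset L_k(Q_2)L_k(Q_1)$.

Since $\cB$ normalizes $\cA$, the vector $\eta=P_\cA P_\cB\xi$ is fixed by both groups, and
$$
\|\xi-\eta\|\le2\delta_\xi(A(\iota))+\delta_\xi(L_k(Q_1))+\delta_\xi(L_k(Q_2)).
$$
It remains to show that {\it $\eta$ is fixed by $L_{k+1}(Q)$.}

Fix distinct $i,j\le k$ and a point $p\in\Int Q_0$. In the plane $(x_i,x_j)$ choose a center $(a_i,a_j)$
near $(p_i,p_j)$ but different from it. Let $\alpha$ be the polar angle, let $r$ be half of the squared distance to the center,
and let $z$ be the remaining coordinates $x_l$. Then $(\alpha,\theta,(r,z))$ is a toric chart around
$S^1\times\{p\}$. The fields $h(r,z)\pa_\theta$ generate flows in $\cA$. The fields $h(r,z)\pa_\alpha$ have the form
$X_{ij}(\psi(r,z))$, with $\psi$ supported in a small disk times a small box, and generate flows in $\cB$.
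So Lemma \ref{l:mautner} shows that $\frg_\eta$ contains
$$
X_{\alpha\theta}(\phi)=X_{j\theta}\bigl((x_i-a_i)\phi\bigr)-X_{i\theta}\bigl((x_j-a_j)\phi\bigr)
$$
for all $\phi$ supported near $S^1\times\{p\}$. Subtract the results for two centers that differ only in $a_j$.
We get $X_{i\theta}(\phi)\in\frg_\eta$. By a partition of unity, this holds for all
$\phi\in C_c^\infty(S^1\times\Int Q_0)$ and all $i\le k$.

Finally, let $\phi\in C_c^\infty(\Int Q)$. Take $Y=X_{j\theta}(\psi)\in\frg_\eta$ with $\psi=\theta^2/2$ near the support of $\phi$.
There $Y=\theta\pa_j$, and
$$
X_{ij}(\phi)=X_{i\theta}(\theta\,\pa_j\phi)-[Y,X_{i\theta}(\phi)]\in\frg_\eta .
$$
By (C), the vector $\eta$ is fixed by $L_{k+1}(Q)$. \hfill$\square$

\sm

The closure of a ball lies in a cell. So Lemma \ref{l:dominate} and \eqref{eq:good} give, with no assumption on $\pi$:
{\it for each ball $B$ there is a finite set $F_B\subset G$ such that, for all $\rho$ and $\xi$,}
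\begin{equation}\label{eq:local}
\delta_\xi(G(B))\le20\,C(n)\max_{s\in F_B}\|s\xi-\xi\|.
\end{equation}

{\bf \punct\label{s:measure} Proof of Theorem \ref{th:T}. Convergence in measure.}
For $\eta\in H$ and an open set $O$, put
$$
\nu_\eta(O)=\lim_{\epsilon\to0}\ \sup\bigl\{\|g\eta-\eta\|:\ g\in G(O),\ |g|\le\epsilon\bigr\}.
$$
This is a seminorm in $\eta$, bounded by $2\|\eta\|$ and monotone in $O$. Moreover,
$\nu_{g\eta}(gO)=\nu_\eta(O)$ for $g\in G$.

\begin{lemma}\label{l:two}
Let $O$ be an open set identified with $(-1,1)^n$ by any diffeomorphism, or let $O=M=S^n\subset\R^{n+1}$.
Let $O_1=\{x_1<s\}$ and $O_2=\{x_1>s'\}$, where $-1<s'<s<1$. Then
$$
\nu_\eta(O)\le C'\bigl(\nu_\eta(O_1)+\nu_\eta(O_2)\bigr),
$$
where $C'$ depends only on $n$.
\end{lemma}

{\sc Proof.} Take a sequence $g\in G(O)$ with $|g|\to0$. We omit its index, and $o(1)$ refers to this index.
Call an element $k$ {\it light} if it lies in $G(O_1)$ or $G(O_2)$ and $|k|=o(1)$.
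A light element moves $\eta$ by at most $\nu_\eta(O_1)+\nu_\eta(O_2)+o(1)$.

\sm

{\it Step 1. We write $g=k^-k^+w$, where $k^\pm$ are light, $w\in G(W)$, and $W$ is the complement in $O$ of finitely
many disjoint closed balls, with $\vol W=o(1)$.}

Let $O^-\subset O_1$ and $O^+\subset O_2$ be the two sides of the hypersurface $x_1=(s+s')/2$.
The points $x$ such that $x$ and $gx$ lie on the same side form an open set, whose complement has volume $o(1)$.
In this set choose finitely many disjoint closed balls $\beta_l$, round in volume preserving coordinates, that
fill $O$ up to volume $o(1)$. By (B), there are $k^\pm\in G(O^\pm)$ such that $k=k^-k^+$ agrees with $g$ on these balls.
So $w=k^{-1}g$ lies in the group $D$ of compactly supported diffeomorphisms of $O$ that are identical on the balls.

Restriction of diffeomorphisms to $\bigcup\beta_l$ is a fibration over the space of embeddings \cite{Pal}.
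The space of ordered configurations of points in $O$ is simply connected. So the fundamental group of the space of
embeddings is generated by full turns of single balls. Extend such a turn to a slightly larger ball, as a rotation
through an angle depending on the radius. It ends with an element $s_l\in D$ lying in $G(O^-)$ or $G(O^+)$.
By the exact homotopy sequence, after multiplying $k$ by some of the $s_l$ we may assume that $w$ lies in the identity
component of $D$. The elements $k^\pm$ are light, since $k=g$ outside a set of volume $o(1)$.
Let $W$ be the complement of slightly smaller closed balls. It is simply connected, and $w\in G(W)$ by (A).

\sm

{\it Step 2. We write $w=w'w''$, where each factor lies in $G(U)$ for some cell $U\subset W$.}

Identify $W$ with the complement in $\R^n$ of finitely many closed round balls that have disjoint projections along
the first axis. Draw a ray parallel to this axis from each ball to infinity, and let $\gamma$ be the union of the rays.
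Then $W\setminus\gamma$ is a cell. Let $w_t$ be an isotopy defining $w\in G(W)$. The set $Z=\bigcup_tw_t(\gamma)$ is closed in $W$.
Its projection to $\R^{n-1}$ has measure zero, because $n-1>2$. So there is another such system of rays $\gamma'$, disjoint from $Z$.
Multiply the potentials of $w_t$ by a function equal to $1$ near $Z$ and to $0$ near $\gamma'$.
We get a flow $w'_t\in G(W\setminus\gamma')$ that agrees with $w_t$ near $\gamma$.
Put $w'=w'_1$. Then $w''=w'^{-1}w\in G(W\setminus\gamma)$ by (A).

\sm

We apply Lemma \ref{l:dominate} to these two cells. It now suffices to prove the following.

\sm

{\it Step 3. If the image $Z_0\subset O$ of a toric chart $\iota$ has volume $o(1)$, then any $a\in A(\iota)$ is a product
of $3\cdot2^{n-2}$ light elements.}

Put $E=O\setminus O_2$. This is a connected, relatively closed subset of $O_1$. There is a diffeomorphism $f$ of $O_1$,
isotopic to the identity with compact support, such that $f(Z_0)\cap E=\varnothing$. (It need not preserve volume.
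In the cube we push along the first axis. In the sphere we push away from a point of $E\setminus Z_0$.)
Choose a closed ball $\beta\subset O_1$ that meets $f^{-1}(E)$ and satisfies $\vol(O_1\setminus\beta)=o(1)$.

Cover the support in $\Int V$ of the functions defining $a$ by slightly enlarged cubes of a fine grid.
Split the cubes into $2^{n-2}$ families, each consisting of pairwise disjoint closed cubes.
A partition of unity writes $a$ as a product of $2^{n-2}$ factors. Consider one factor $a'$.
It is the time-one map of a field supported in the union $Y$ of the sets $\iota(\T^2\times q)$ over the cubes $q$ of one family.

If the grid is fine enough, then $\beta\setminus Y$ lies in one component $O_0$ of $O_1\setminus Y$.
Indeed, join two of its points by a path in $\beta$. Whenever the coordinate $v$ of the path crosses a cube $q$,
lead $v$ around $q$ and leave $\alpha$, $\theta$ unchanged. This is possible since $n-2\ge2$.
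For a fine grid the new path is close to the old one, so it stays in $O_1$. Thus
$$
\vol(O_1\setminus O_0)=o(1),\qquad f^{-1}(E)\subset O_0 .
$$

Next we make $f$ volume preserving. Put $\mu'=f_*\mu$ and $O'=f(O_0)\supset E$. Eventually
$\mu'(O')=\mu(O_0)>\mu(E)$. So there is a volume form $\mu''$ on $O_1$ such that $\mu''=\mu$ near $E$,
and $\mu''-\mu'$ has compact support in $O'$ and integral zero. (Interpolate between $\mu$ and $\mu'$ near $E$,
and then adjust the integral inside $O'\setminus E$.) By (A), a diffeomorphism $u_1$ supported in $O'$ takes $\mu'$ to $\mu''$.
The form $\mu''-\mu$ has compact support in the connected set $O_1\cap O_2$ and has integral zero.
So a diffeomorphism $u_2$ supported there takes $\mu''$ to $\mu$. The map $p=u_2u_1f$ lies in $G(O_1)$, and
$p(Y)=u_2f(Y)\subset O_2$.

Finally, $p^{-1}$ maps $O_0\cap p(O_0)$ into $O_0$. Extend this map to an element of $\Ams(O_0)$,
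and approximate the extension by $u\in G(O_0)$, using (B). The set $O_0\cap p(O_0)$ fills $O_1$ up to volume $o(1)$.
So for a good enough approximation $pu$ is light. Since $pu=p$ on $Y$, the element $(pu)a'(pu)^{-1}$ is the time-one
map of a field supported in $p(Y)$. This is a compact subset of the cell $O_2$ of volume $o(1)$, so this element
is light too. Hence $a'$ is a product of three light elements. \hfill$\square$

\sm

Denote by $H_0$ the set of vectors $\eta$ such that $\nu_\eta(B)=0$ for all balls $B$.
It is a closed $G$-invariant subspace.

\begin{lemma}\label{l:walls}
Let $\Sigma$ be a closed hypersurface, or the $(n-1)$-skeleton of a smooth triangulation of $M$.
Then any vector $\eta$ fixed by $G(M\setminus\Sigma)$ lies in $H_0$.
\end{lemma}

{\sc Proof.} Let $Z$ be the set of points that have no neighborhood $O$ with $\nu_\eta(O)=0$.
It is a closed subset of $\Sigma$. Let $O$ be a product of intervals that is relatively compact in a chart, with
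$\ov O\cap Z=\varnothing$. Cutting $O$ repeatedly and applying Lemma \ref{l:two}, we get $\nu_\eta(O)=0$.
Each ball lies in a product of intervals that is relatively compact in a chart. So it suffices to show that $Z$ is empty.

Suppose that near a point $p$ the set $Z$ lies in a hypersurface. Choose volume preserving coordinates centered at $p$
in which the hypersurface is $x_1=0$. Let $O$ be a small cube around $p$, and put
$O_1=O\cap\{x_1<\epsilon\}$, $O_2=O\cap\{x_1>-\epsilon\}$. Let $g_t\in G$ be a flow that acts near $\ov O$, for small $t$, as the shift of $x_1$ by $t$.
The closure of $g_{-2\epsilon}O_1$ misses $Z$, so $\nu_\eta(g_{-2\epsilon}O_1)=0$. Hence
$$
\nu_\eta(O_1)=\nu_{g_{-2\epsilon}\eta}(g_{-2\epsilon}O_1)\le2\|g_{-2\epsilon}\eta-\eta\|,
$$
and similarly for $O_2$. The constant in Lemma \ref{l:two} does not depend on $\epsilon$. Letting $\epsilon\to0$,
we get $\nu_\eta(O)=0$, that is, $p\notin Z$.

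This settles the case of a hypersurface. For a triangulation, it shows that if $Z$ lies in the $k$-skeleton, $k\le n-1$,
then $Z$ misses the open $k$-simplices. We finish by downward induction. \hfill$\square$

\sm

Let $B$ be a ball. The action of $G(B)$ on $H_0$ is continuous for convergence in measure. The group $G(B)$
is dense in $\Ams(B)$, and the unitary group is complete in its two-sided strong uniformity.
So this action extends to a unitary representation $\rho_B$ of $\Ams(B)$ in $H_0$. By (B),
\begin{equation}\label{eq:compatible}
\rho_B=\rho_{B'}\quad\text{on $\Ams(O)$, for any connected open set $O\subset B\cap B'$.}
\end{equation}

{\bf \punct\label{s:global} Proof of Theorem \ref{th:T}. The fundamental group.}
Now let $\pi$ have property (T). In particular, $\pi/[\pi,\pi]$ is finite.
Choose a smooth triangulation with $n$-simplices $\Delta_1,\dots,\Delta_k$, so fine that
any two adjacent simplices $\Delta_i$, $\Delta_j$ (those with a common $(n-1)$-face) lie in a ball $B_{ij}$.
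By (A), we may assume that all the simplices have the same volume.

Let $X$ be the set of $n$-simplices of the universal covering $\wt M$. The permutations of $X$ commuting with $\pi$
form a group $\Gamma\cong\pi^k\rtimes S_k$. A {\it pair} is a set $\{x,y\}\subset X$ whose elements lie over different simplices of $M$.
For a pair, let $\tau(x,y)\in\Gamma$ exchange $\gamma x$ with $\gamma y$ for all $\gamma\in\pi$ and fix all other elements.
Let $\Lambda$ be the group with one generator $t(x,y)$ for each $\pi$-orbit of pairs, and with the relations
\begin{gather}
t(x,y)^2=1,\label{eq:r1}\\
t(x,y)\,t(u,v)\,t(x,y)=t\bigl(\tau(x,y)u,\,\tau(x,y)v\bigr).\label{eq:r2}
\end{gather}
Groups of this type were studied by Sinchuk \cite{Sin}. Let $S\subset\Lambda$ be the finite set of generators $t(x,y)$
with $x$ and $y$ adjacent.

\begin{lemma}\label{l:Lambda}
The group $\Lambda$ is generated by $S$ and has property {\rm(T)}.
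\end{lemma}

{\sc Proof.} Let $\{x,y\}$ be a pair, with $x$ over $\Delta_i$. Remove $\Delta_i$ and the $(n-2)$-skeleton from $M$.
The remaining set is connected, and its fundamental group maps onto $\pi$. So its preimage in $\wt M$ is connected.
Hence there is a chain of adjacent simplices $y=y_0,\dots,y_m$, none of them over $\Delta_i$, with $y_m$ adjacent to $x$.
By \eqref{eq:r2},
$$
t(x,y_r)=t(y_r,y_{r+1})\,t(x,y_{r+1})\,t(y_r,y_{r+1}),
$$
so $S$ generates $\Lambda$. As $S$ consists of involutions, $\Lambda/[\Lambda,\Lambda]$ is finite.

Consider the homomorphism $\Lambda\to\Gamma$, $t(x,y)\mapsto\tau(x,y)$. Its kernel is central by \eqref{eq:r2}.
Its image contains all the elements of $\pi^k$ obtained from $(\gamma,\gamma^{-1},1,\dots,1)$ by permuting the entries.
Taking commutators ($k\ge3$), we see that the image contains $[\pi,\pi]^k$.
So the image has finite index in $\Gamma$ and has property (T). By a theorem of Serre (\cite{BHV}, Theorem 1.7.11),
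a discrete central extension of a Kazhdan group is a Kazhdan group if its Abelianization is finite. \hfill$\square$

\sm

Choose closed balls $c_i\subset\Int\Delta_i$ of equal volume, and identify each of them with the same measure space $\Omega$.
Every $x\in X$ contains a copy of one of these balls. Let $x_1,\dots,x_m\in X$ lie over different simplices.
A ball $B\subset M$ is {\it adapted} to $x_1,\dots,x_m$ if one lift of $B$ contains the corresponding copies.
Adapted balls exist: join the $c_i$ in question by a tree of disjoint arcs in the required homotopy classes, and thicken the union.

Let $x$, $y$ lie over $\Delta_i$, $\Delta_j$, $i\ne j$, and let $A\subset\Omega$ be measurable.
Take a ball $B$ adapted to $x,y$, and let $t(x,y;A)$ be the image under $\rho_B$ of the involution that exchanges the copies
of $A$ in $c_i$ and $c_j$.

{\it This operator does not depend on $B$.} Indeed, $B$ contains an arc $\ell$ that joins $\pa c_i$ to $\pa c_j$ outside $c_i\cup c_j$.
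By \eqref{eq:compatible}, all balls containing $c_i\cup\ell\cup c_j$ give the same operator.
So the operator does not change under isotopies of $\ell$. The arcs coming from two adapted balls are homotopic
in $M\setminus\Int(c_i\cup c_j)$, with ends sliding on the spheres. Since $n\ge4$, they are isotopic.

For $f\in\Ams(\Omega)$, let $f^{(i)}$ be the operator of $f$ acting on $c_i$, and put $\wh f=f^{(1)}\cdots f^{(k)}$.

\begin{lemma}\label{l:relations}
{\rm a)} For fixed $A$, the operators $t(x,y;A)$ satisfy \eqref{eq:r1} and \eqref{eq:r2}.

{\rm b)} If $A\cap A'=\varnothing$, then $t(x,y;A)$ commutes with all $t(u,v;A')$, and
$t(x,y;A\cup A')=t(x,y;A)\,t(x,y;A')$.

{\rm c)} $\wh f\;t(x,y;A)\;\wh f^{-1}=t(x,y;fA)$.
\end{lemma}

{\sc Proof.} An identity that involves one pair holds already in $\Ams(B)$, for an adapted ball $B$ containing all the $c_i$.
Now consider two pairs $\{x,y\}$ and $\{u,v\}$. Suppose that their projections to $M$ have at most one common simplex.
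After a deck transformation of $\{u,v\}$, elements with the same projection coincide. Then one ball $B$ is adapted
to all of them, and the identities hold in $\Ams(B)$.

If the two pairs have the same projection, take $z$ over a third simplex. By the case just treated,
$t(u,v;A')=t(u,z;A')\,t(z,v;A')\,t(u,z;A')$ for every $A'$. We apply the same case to each of the three factors,
and get \eqref{eq:r2} and the commutation in b). \hfill$\square$

\sm

Let $\xi\in H$, and let $\epsilon$ be the maximum of $\delta_\xi(G(B_{ij}))$ over all adjacent $\Delta_i$, $\Delta_j$.
By \eqref{eq:local}, the theorem will follow if we find a $G$-fixed vector within distance $\mathrm{const}\cdot\epsilon$ of $\xi$.

The groups $G(\Int\Delta_i)$ commute. The vector $\eta=\prod_iP_{G(\Int\Delta_i)}\,\xi$ is fixed by all of them, and
$\|\xi-\eta\|\le k\epsilon$. By Lemma \ref{l:walls}, $\eta\in H_0$. By continuity, $\eta$ is fixed by all the operators $\wh f$,
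and each element of $\rho_{B_{ij}}(\Ams(B_{ij}))$ moves $\eta$ by at most $\epsilon_1=(2k+1)\epsilon$.
For $s=t(x,y)\in S$ write $s(A)=t(x,y;A)$. One of the balls $B_{ij}$ is adapted to $x,y$, so
\begin{equation}\label{eq:sA}
\|s(A)\eta-\eta\|\le\epsilon_1\qquad\text{for all $s\in S$ and $A\subset\Omega$.}
\end{equation}

By Lemma \ref{l:Lambda}, there is $\kappa>0$ such that in every unitary representation of $\Lambda$ the positive operator
$\frac12\bigl(1+|S|^{-1}\sum_{s\in S}s\bigr)$ is at most $1-\kappa$ on the orthogonal complement of the fixed vectors.
The number $\kappa$ depends only on the triangulation.

Take a finite partition $\Omega=\bigsqcup A_r$. By Lemma \ref{l:relations}, the sets $A_r$ define commuting representations
of $\Lambda$ in $H_0$. Let $P$ be the projection onto their common fixed vectors, and put
$$
T=\prod_r\ \frac12\Bigl(1+\frac1{|S|}\sum_{s\in S}s(A_r)\Bigr).
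$$
The factors are commuting positive contractions. Therefore $T=1$ on the range of $P$, and $T\le1-\kappa$ on its complement.
On the other hand, expand the product and use Lemma \ref{l:relations}.b. We see that $T$ is a convex combination of operators
$\prod_{s\in S}s(A^s)$ with disjoint sets $A^s$. So \eqref{eq:sA} gives a bound that does not depend on the partition:
$$
\kappa\|\eta-P\eta\|\le\|\eta-T\eta\|\le|S|\,\epsilon_1 .
$$
Under refinement of partitions, the projections $P$ decrease to the projection $P_\infty$ onto the vectors fixed by all
$t(x,y;A)$. The vector $\eta'=P_\infty\eta$ satisfies $\|\eta-\eta'\|\le|S|\epsilon_1/\kappa$.

By Lemma \ref{l:relations}.c, $\eta'$ is fixed by all $\wh f$. Hence the continuous function
$f\mapsto\langle f^{(i)}\eta',\eta'\rangle$ on $\Ams(\Omega)$ is invariant under conjugation.
Any involution of $\Omega$ has conjugates arbitrarily close to the identity (exchange neighboring short segments),
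and involutions generate a dense subgroup. So $\eta'$ is fixed by each $f^{(i)}$.
Any element of $\Ams(c_i\cup c_j)$ is an exchange of two copies of a set $A$, multiplied on both sides by elements
of $\Ams(c_i)\times\Ams(c_j)$. Therefore $\eta'$ is fixed by $\rho_{B_{ij}}(\Ams(c_i\cup c_j))$ for all adjacent $\Delta_i$, $\Delta_j$.

Now let the balls $c_i$ increase and exhaust $\Int\Delta_i$. Let $\zeta\in H_0$ be a weak limit point of the vectors $\eta'$. Then
$$
\|\xi-\zeta\|\le k\epsilon+|S|\,\epsilon_1/\kappa ,
$$
and $\zeta$ is fixed by all the groups $\rho_{B_{ij}}(\Ams(\Delta_i\cup\Delta_j))$. The interiors of the sets $\Delta_i\cup\Delta_j$
cover the complement of the $(n-2)$-skeleton $\Sigma'$. By (C), $\zeta$ is fixed by $G(M\setminus\Sigma')$.
For any ball $B$, the set $B\setminus\Sigma'$ is connected and has full measure in $B$. So $G(B\setminus\Sigma')$ is dense in $\Ams(B)$,
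and $\zeta$ is fixed by $G(B)$. By (C) again, $\zeta$ is fixed by $G(M)$. Since $H_1(M,\R)=0$, we have $G(M)=G$.
Thus $\bigcup F_{B_{ij}}$ is a finite Kazhdan set. \hfill$\square$

\sm

{\bf \punct Proof of Theorem \ref{th:converse}.} We use sections of flat bundles, a standard source of representations
of groups of diffeomorphisms. Let $\wh G$ be the group of diffeomorphisms of $\wt M$ obtained by lifting isotopies in $G$.
It commutes with $\pi$, so the kernel of $\wh G\to G$ lies in the center of $\pi$.

Let $(\sigma,V)$ be a nontrivial irreducible unitary representation of $\pi$. Let $H_\sigma$ be the space of functions
$F:\wt M\to V$ such that $F(\gamma x)=\sigma(\gamma)F(x)$ and $\|F\|\in L^2(M)$. The group $\wh G$ acts in $H_\sigma$ by changes of variable,
and the kernel acts by scalars. Hence $H_\sigma\otimes\ov H_\sigma$ is a unitary representation of $G$.

{\it It has no nonzero fixed vectors.} Indeed, a fixed vector is a $\pi\times\pi$-equivariant function
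$\wt M\times\wt M\to V\otimes\ov V$. It is invariant under $G(B)\times G(B')$ for any disjoint balls $B$, $B'$.
So it is locally constant, almost everywhere, outside the preimage of the diagonal of $M\times M$.
This preimage has codimension $n\ge2$, so the function is constant. Its value is fixed by $\pi\times\pi$, hence is zero.

Suppose that $\pi$ does not have property (T). By \cite{BHV}, Theorem 1.2.5, there are nontrivial irreducible representations $\sigma_j$
and unit vectors $v_j$ such that $\|\sigma_j(\gamma)v_j-v_j\|\to0$ for each $\gamma\in\pi$.
Let $F_j\in H_{\sigma_j}$ be equal to $v_j$ on a fixed bounded fundamental domain. The elements of a compact subset of $G$ have lifts
that move the points of $\wt M$ by a uniformly bounded distance. Therefore the vectors $F_j\otimes\ov F_j$, which have constant norm,
are asymptotically invariant, uniformly on each compact subset of $G$. So $G$ has no Kazhdan set. \hfill$\square$

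\sm

{\bf \punct Proof of Theorem \ref{th:spherical}.} Let $(\rho,H)$ be an irreducible representation with a nonzero $K$-fixed vector.
By Lemma \ref{l:walls}, applied to the equator, this vector lies in $H_0$. Hence $H_0=H$.
By Lemma \ref{l:two} for the sphere, $\nu_\eta(S^n)=0$ for all $\eta\in H$. So $\rho$ extends to an irreducible unitary
representation of $\Ams(S^n)$. By (B), the closure of $K$ in this group is $\Ams(S_+)\times\Ams(S_-)$, where $S_-$ is the opposite hemisphere.

We use the following theorem of Neretin (\cite{N3}; \cite{N2}, Chapter VIII):
{\it every irreducible unitary representation of $\Ams$ is contained in a tensor power $(L^2_0)^{\otimes m}$,
where $L^2_0$ is the space of square integrable functions with mean zero.}

A function on $(S^n)^m$ that is invariant under $\Ams(S_+)\times\Ams(S_-)$ is constant on each of the $2^m$ products of hemispheres.
So the $K$-fixed vectors in $(L^2_0)^{\otimes m}$ are the multiples of $\chi^{\otimes m}$, where $\chi=\pm1$ on $S_\pm$.
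Thus $\dim H^K=1$, and the spherical function is
$$
\langle\chi\circ g^{-1},\chi\rangle^m=\Phi_m(g).
$$

Conversely, consider the cyclic span of $\chi^{\otimes m}$ under $G$. A projection in its commutant sends $\chi^{\otimes m}$
to a $K$-fixed vector, that is, to a multiple of $\chi^{\otimes m}$. So this projection is $0$ or $1$
(cf.\ the proof of Theorem 4 in \cite{N1}). The cyclic span is therefore irreducible, and every $\Phi_m$ is a spherical function.
\hfill$\square$

\end{document}
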